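\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\Leb}{\mathrm{Leb}}

\begin{document}
\title{Center Lyapunov exponents and accessibility\\ for $C^1$ diffeomorphisms of $\T^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a $C^1$ partially hyperbolic diffeomorphism of $\T^d$ with one-dimensional center, homotopic to an irreducible Anosov automorphism $A$. We prove that all periodic points of $f$ have the center Lyapunov exponent of $A$ exactly when $f$ is Anosov and $su$-integrable. If the strong leaves of $f$ are uniformly properly embedded in $\R^d$, this is also equivalent to the failure of accessibility. Properness is automatic when $d=3$, when $f$ is Anosov, and when $f$ is joined to $A$ by a partially hyperbolic path. Assuming properness but not irreducibility, we show that $f$ is ergodic whenever it is $C^{1+\alpha}$ and conservative.
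\end{abstract}

\section{Introduction}

We call a $C^1$ diffeomorphism $f$ of a closed manifold $M$ partially hyperbolic when $TM$ is the sum of three nontrivial continuous invariant bundles $E^s,E^c,E^u$ and, for some Riemannian metric and some $\kappa<1$,
\begin{equation}\label{eq:ph}
\|Df(v^s)\|\le\kappa\min\{1,\|Df(v^c)\|\},\qquad
\|Df(v^u)\|\ge\kappa^{-1}\max\{1,\|Df(v^c)\|\}
\end{equation}
for all unit vectors $v^*\in E^*$ based at a common point. \emph{Throughout the paper, $\dim E^c=1$.} The bundles $E^s$ and $E^u$ are tangent to the strong foliations. The map $f$ is accessible if any two points are joined by a path made of finitely many arcs in strong leaves. It is $su$-integrable if the strong foliations subfoliate a foliation tangent to $E^s\oplus E^u$.

In the program of Pugh and Shub \cite{PS}, accessibility is the mechanism behind ergodicity. With one-dimensional center, an accessible conservative $C^{1+\alpha}$ diffeomorphism is ergodic \cite{BW,HHU2}, so the task is to describe the non-accessible ones. For dimension three this is the subject of the Ergodic Conjecture of Hertz, Hertz and Ures \cite{HHU1}. In the Anosov homotopy classes of $\T^3$, Hammerlindl and Ures \cite{HU} showed that a non-ergodic example would be conjugate to its linear part. Gan and Shi then proved the next theorem for conservative maps, which rules out such examples. Hammerlindl and Shi removed the assumption on volume.

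\begin{theorem*}[\cite{GaS,HS}]
For a $C^{1+\alpha}$ partially hyperbolic diffeomorphism $f$ of $\T^3$ homotopic to an Anosov automorphism $A$, three properties are equivalent: non-accessibility, $su$-integrability, and equality of all periodic center exponents with that of $A$. They force $f$ to be Anosov.
\end{theorem*}

In higher dimensions the closest work is that of Gogolev and Shi \cite{GoS}, who also treat centers of larger dimension. They derive rigidity of the center exponents from $su$-integrability when $f$ is $C^2$, irreducible, absolutely partially hyperbolic, center bunched, and already known to be Anosov. They obtain the converse near a generic automorphism.

Here we treat all dimensions and assume only $C^1$ regularity. Hyperbolicity of $f$ is a conclusion, and dynamical coherence is not assumed. Let $f:\T^d\to\T^d$ be partially hyperbolic and homotopic to an Anosov automorphism $A$ with eigenvalues $|\lambda_1|\le\dots\le|\lambda_d|$. Put
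$$
s=\dim E^s,\qquad u=\dim E^u,\qquad \lambda_c(A)=|\lambda_{s+1}|.
$$
The automorphism $A$ is irreducible if its characteristic polynomial is irreducible over $\mathbb Q$. We say that $f$ is \emph{proper} if for each $R$ there is $R'$ such that any two points of a lifted strong leaf which are $R$-close in $\R^d$ are $R'$-close in that leaf.

\begin{theorem}\label{thm:main}
Let $f$ be a $C^1$ partially hyperbolic diffeomorphism of $\T^d$, $d\ge3$, homotopic to an irreducible Anosov automorphism $A$. The following are equivalent:
\begin{enumerate}
\item every periodic point of $f$ has center Lyapunov exponent $\log\lambda_c(A)$;
\item all periodic points of $f$ have one and the same nonzero center Lyapunov exponent;
\item $f$ is Anosov and $su$-integrable;
\item $f$ is proper and not accessible.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:classes}
In the setting of Theorem \ref{thm:main}, suppose that $d=3$, or that $f$ is Anosov, or that $f$ is joined to $A$ by a path of partially hyperbolic diffeomorphisms. Then non-accessibility, $su$-integrability and Item 1 are equivalent, and each implies that $f$ is Anosov.
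\end{corollary}

In particular, the theorem of \cite{GaS,HS} is true for $C^1$ diffeomorphisms. The proof in \cite{GaS} uses the Livshits theorem and $C^1$ holonomies, and neither is available in this regularity.

For reducible $A$, rigidity depends on the arithmetic of $\lambda_c(A)$. Recall that a Pisot number is a real algebraic integer greater than $1$ whose other conjugates lie in the open unit disc.

\begin{theorem}\label{thm:reducible}
Let $f$ be a proper, non-accessible $C^1$ partially hyperbolic diffeomorphism of $\T^d$, homotopic to any Anosov automorphism $A$.
\begin{enumerate}
\item If neither $\lambda_c(A)$ nor its inverse is a Pisot number, then $f$ is Anosov and $su$-integrable, and every invariant measure has center exponent $\log\lambda_c(A)$.
\item If $f$ is $C^{1+\alpha}$ and preserves a smooth volume, then $f$ is Anosov and $su$-integrable.
\end{enumerate}
\end{theorem}

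\begin{corollary}\label{cor:ergodic}
A proper conservative $C^{1+\alpha}$ partially hyperbolic diffeomorphism of $\T^d$ in an Anosov homotopy class is ergodic. This applies to every conservative $C^{1+\alpha}$ diffeomorphism joined to an Anosov automorphism by a path of partially hyperbolic diffeomorphisms with one-dimensional center.
\end{corollary}

\begin{remark}
Irreducibility in Theorem \ref{thm:main} and the Pisot condition in Theorem \ref{thm:reducible} are both sharp; see Proposition \ref{prop:examples}. We do not know whether a non-proper $f$ exists when $d\ge4$, and we have not been able to drop properness from Item 4. This is related to \cite[Question 1]{FPS}.
\end{remark}

\noindent{\bf Organization of this paper:} Section \ref{sec:semi} shows that the semi-conjugacy sends $su$-leaves to parallel hyperplanes. Section \ref{sec:int} derives hyperbolicity and $su$-integrability from constant periodic data. Section \ref{sec:rig} derives rigidity of the center exponents from non-accessibility and completes the proof of Theorem \ref{thm:main}. Section \ref{sec:erg} contains the conservative case and the examples.

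\section{Semi-conjugacy and $su$-leaves}\label{sec:semi}

From now on $f$ is a $C^1$ partially hyperbolic diffeomorphism of $\T^d$ homotopic to an Anosov automorphism $A$, and $F$ is a lift of $f$. We use a continuous Riemannian metric which satisfies \eqref{eq:ph} and makes the three bundles orthogonal, and write $\dist$ for its distance. The lifted strong foliations are $W^s,W^u$, with leaf distances $d_s,d_u$. Put
$$
J_n(x)=\|DF^n|_{E^c(x)}\|,\qquad J=J_1 .
$$
A center curve is a regular $C^1$ curve tangent to $E^c$. By Peano's theorem, a complete one passes through each point. The letter $C$ denotes constants that may change from line to line.

Let $\R^d=L^s\oplus L^u$ be the hyperbolic splitting of $A$. Fix a Euclidean norm and $a>1$ such that $L^s\perp L^u$, and $A|_{L^u}$ and $A^{-1}|_{L^s}$ expand by at least $a$. Both $\Z^d+L^s$ and $\Z^d+L^u$ are dense in $\R^d$. By Franks \cite{F}, there is a continuous surjection $H=H^s+H^u:\R^d\to L^s\oplus L^u$ such that $H\circ F=A\circ H$ and $H-{\rm Id}$ is $\Z^d$-periodic. It induces $h:\T^d\to\T^d$. Two points have the same image under $H$ exactly when their full $F$-orbits stay at bounded distance. If $f$ is Anosov, then $h$ is a homeomorphism \cite{F,M}.

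\begin{theorem}[{\cite{HHU2}; see also \cite{D,H}}]\label{thm:lam}
The union $\Gamma$ of the non-open accessibility classes of $f$ is compact and invariant. It is laminated by these classes, which are complete $C^1$ immersed hypersurfaces tangent to $E^s\oplus E^u$.
\end{theorem}

So $f$ is accessible exactly when $\Gamma=\emptyset$, and $su$-integrable exactly when $\Gamma=\T^d$. The leaves of the lift $\tilde\Gamma\subset\R^d$ will be called $su$-leaves.

\begin{remark}\label{rk:open}
Let $\ell$ be a linear functional such that $\ell\circ H$ is constant on all strong leaves. On the full preimage of an accessibility class, $\ell\circ H$ takes countably many values. Hence it is locally constant outside $\tilde\Gamma$.
\end{remark}

\begin{lemma}\label{lem:local}
For each $\e\in(0,1)$ there is $\delta>0$ with the following property. Let $\dist(x,y)<\delta$, and let $\gamma$ be a center curve extending for length at least $2\dist(x,y)$ on both sides of $x$. Then there are $x_1\in\gamma$ and $x_2\in W^u(x_1)$ such that $y\in W^s(x_2)$ and the arc of $\gamma$ from $x$ to $x_1$ has length at most $(1+\e)\dist(x,y)$.
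\end{lemma}

\begin{proof}
Write the strong plaques near $x$ as graphs over $E^u(x)$ and $E^s(x)$. Given a small $v=v^c+v^u+v^s\in T_x\R^d$, move along $\gamma$ by signed length $v^c$, then along the unstable plaque by $v^u$, then along the stable plaque by $v^s$. The endpoint is continuous in $v$ and equals $x+v+o(\|v\|)$, uniformly in $x$ and $\gamma$. By Brouwer's theorem it equals $y$ for some $v$ with $\|v\|\le(1+\e)\dist(x,y)$. Orthogonality gives $\|v^c\|\le\|v\|$.
\end{proof}

The next lemma is a variant of \cite[Section 3]{FPS}.

\begin{lemma}\label{lem:proper}
We have $H(W^*(x))\subset H(x)+L^*$ for $*=s,u$. The map $f$ is proper if and only if $H$ is injective on every strong leaf. It is proper if $d=3$, if it is Anosov, or if it is joined to $A$ by a partially hyperbolic path.
\end{lemma}

\begin{proof}
We consider $y\in W^u(x)$; the stable case is symmetric. The vectors $A^{-n}(Hx-Hy)$, $n\ge0$, are bounded, so $Hx-Hy\in L^u$. If $f$ is proper and $Hx=Hy$, then $d_u(F^nx,F^ny)$ is bounded, so $x=y$.

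Conversely, assume injectivity and put $K=\max\|Df\|$. By compactness there is $\eta>0$ such that $|Hx-Hy|\ge\eta$ whenever $1\le d_u(x,y)\le K$. If $d_u(x,y)\ge K^n$, then some $F^{-j}$ with $j\ge n$ brings the pair into this range, so $|Hx-Hy|\ge a^n\eta$. As $H-{\rm Id}$ is bounded, $f$ is proper.

This covers Anosov maps. For $d=3$ the strong foliations are quasi-isometric \cite{Po,HP}. On the connected component of $A$ in the space of partially hyperbolic diffeomorphisms, \cite[Sections 3 and 5]{FPS} shows that $H$, followed by the projection to the corresponding strong subspace of $A$, is uniformly proper on strong leaves. Each of these properties implies properness.
\end{proof}

Suppose that $f$ is proper. Invariance of domain gives $s\le\dim L^s$ and $u\le\dim L^u$. All our theorems are unchanged when $f$ is replaced by $f^{-1}$, so we may assume that
\begin{equation}\label{eq:dim}
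\dim L^s=s,\qquad\dim L^u=u+1 .
\end{equation}
Then $H^s:W^s(x)\to L^s$ is a proper injection between manifolds of equal dimension, hence a homeomorphism. For $z\in L^s$, let $r_z(x)$ be the point of $W^s(x)$ at which $H^s=z$. By properness $d_s(x,r_z(x))$ is locally bounded, so $r_z(x)$ is continuous in $(z,x)$.

\begin{lemma}\label{lem:fibers}
If $f$ is proper and satisfies \eqref{eq:dim}, then the fibers of $H$ are connected.
\end{lemma}

\begin{proof}
Let $y=y^s+y^u$, $K=H^{-1}(y)$ and $S=(H^u)^{-1}(y^u)$. The map $x\mapsto(r_{y^s}(x),H^s(x))$ is a homeomorphism from $S$ to $K\times L^s$.

Let $g_n(x)$ be the $L^u$-component of $F^nx-A^ny$. Then $|g_{n+1}-Ag_n|\le C_0:=\sup|F-A|$. Take $R>\sup|H-{\rm Id}|$ with $(a-1)R>C_0$. The open sets $O_n=\{|g_n|>R\}$ increase, and their union is $\R^d\setminus S$. Since $F^n$ is a homeomorphism, $g_n:O_n\to L^u\setminus\{0\}$ is a homotopy equivalence. On $O_n$ the linear homotopy from $g_{n+1}$ to $Ag_n$ avoids $0$. Thus each inclusion $O_n\subset O_{n+1}$ is a homotopy equivalence, and $\R^d\setminus S$ has the homology of the $u$-sphere. Alexander duality for \v Cech cohomology with compact supports \cite[Chapter 6]{Sp} now gives
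$$
\check H^0(K)\cong\check H^s_c(K\times\R^s)\cong H_{u+1}(\R^d,\R^d\setminus S)\cong\Z .
$$
So $K$ is connected.
\end{proof}

The use of a dense group of translations in the next proof is modeled on \cite[Lemma 2.1]{GoS}, where $H$ is a homeomorphism and $\Gamma=\T^d$.

\begin{proposition}\label{prop:linear}
Let $f$ be proper and non-accessible, and assume \eqref{eq:dim}. There is a nonzero linear functional $\ell$ vanishing on $L^s$, with $\ell\circ A=\lambda\ell$ and $|\lambda|>1$, such that $\varphi=\ell\circ H$ and $V=L^u\cap\ker\ell$ satisfy:
\begin{enumerate}
\item For $x\in\tilde\Gamma$ we have $H(W^u(x))=H(x)+V$, and the $su$-leaf of $x$ separates $\{\varphi<\varphi(x)\}$ from $\{\varphi>\varphi(x)\}$.
\item For each $R$ there is $R'$ such that any two points of an $su$-leaf which are $R$-close in $\R^d$ are joined by an unstable arc followed by a stable arc, both of length at most $R'$.
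\item The function $\varphi$ is constant on every strong leaf and weakly monotone on every center curve.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Lambda$ be the $su$-leaf of $x$, and $z=H^s(x)$. The strong foliations have local product structure in $\Lambda$. The map $H^s$ is constant on unstable plaques and injective on stable ones. So in the leaf topology, $\Lambda\cap\{H^s=z\}$ is locally a single unstable plaque. The map $r_z:\Lambda\to\Lambda$ is continuous in this topology, so its connected image lies in $W^u(x)$. That is,
$$
\Lambda=\bigcup_{x'\in W^u(x)}W^s(x').
$$
If $y\in W^s(x')$ and $x'\in W^u(x)$, then $H(x')=H^s(x)+H^u(y)$. Together with properness this gives Item 2. It follows that $\Lambda$ is a closed embedded hypersurface, and that $H$ maps it homeomorphically onto the closed set
$$
\Pi=L^s+H^u(W^u(x))\cong\R^{d-1}.
$$
By the Jordan--Brouwer theorem, each of $\Lambda$ and $\Pi$ has two complementary components and is the boundary of both.

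Let $N^\pm$ be the closed sides of $\Lambda$, and $Y^\pm=H(N^\pm)$. These closed sets cover $\R^d$, and $Y^+\cap Y^-=\Pi$ by Lemma \ref{lem:fibers}. Neither equals $\Pi$. Otherwise $(H|_\Lambda)^{-1}\circ H$ would be a proper retraction of the manifold $N^\pm$ onto its boundary. This is impossible, because the locally finite mod $2$ fundamental class of $\Lambda$ bounds in $N^\pm$. Hence $Y^\pm$ are the two closed sides of $\Pi$.

\begin{claim}
The set $\Pi$ is an affine hyperplane.
\end{claim}

\begin{proof}[Proof of the claim]
For $k\in\Z^d$, the leaf $\Lambda+k$ lies in $N^+$ or in $N^-$. So $\Pi+v$ lies in $Y^+$ or in $Y^-$ for all $v\in\Z^d+L^s$, and by density for all $v\in\R^d$. Let $y_1,y_2\in\Pi$ and $y\in Y^+\setminus\Pi$. The translate $\Pi+(y-y_1)$ contains $y$, so it lies in $Y^+$. In particular $y+y_2-y_1\in Y^+$. Taking closures gives $Y^++(y_2-y_1)\subset Y^+$, and the same holds for $Y^-$. Thus $\Pi+(y_2-y_1)\subset\Pi$ for all $y_1,y_2\in\Pi$. So $\Pi$ is a coset of a closed subgroup homeomorphic to $\R^{d-1}$.
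\end{proof}

The hyperplane of any other $su$-leaf lies in a half-space $Y^\pm$, so all these hyperplanes are parallel. Their direction contains $L^s$, and it is $A$-invariant because $F$ permutes the leaves. Writing it as $\ker\ell$, we obtain $\lambda$ and Item 1.

The group $\ell(\Z^d)$ is dense in $\R$. So for a dense set of $t$, some $su$-leaf separates $\{\varphi<t\}$ from $\{\varphi>t\}$. A strong leaf cannot cross an $su$-leaf, so $\varphi$ is constant on it. The bundle $E^c$ is orientable on $\R^d$, and along an $su$-leaf its positive direction always points to the same side. A center curve therefore meets each $su$-leaf at most once, which gives monotonicity.
\end{proof}

\section{Constant periodic data and $su$-integrability}\label{sec:int}

In this section all periodic points of $f$ have the same center exponent $c\ne0$. Passing to $f^{-1}$ if necessary, we take $c>0$. Properness is not assumed.

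As in \cite{GaS}, we use the following special case of a theorem of Bonatti, Gan and Yang. We combine it with the fixed point count of Manning \cite{M}.

\begin{theorem}[\cite{BGY}]\label{thm:BGY}
Suppose that the homoclinic class of a hyperbolic periodic point $p$ of a $C^1$ diffeomorphism $f$ has a dominated splitting $E\oplus E'$, where $E$ is uniformly contracted and has the stable dimension of $p$. Suppose that for some $c>0$, every periodic point $q$ homoclinically related to $p$, of period $n$, satisfies $\prod_{i<n}\|Df^{-1}|_{E'(f^iq)}\|\le e^{-cn}$. Then the class is hyperbolic.
\end{theorem}

\begin{lemma}\label{lem:Anosov}
The diffeomorphism $f$ is Anosov, with unstable bundle $E^{cu}=E^c\oplus E^u$.
\end{lemma}

\begin{proof}
Let $G=F^n+k$ with $n\ge1$ and $k\in\Z^d$. The map ${\rm Id}-G$ is at bounded distance from ${\rm Id}-A^n$, so it is proper of degree $\pm1$. Every fixed point of $G$ is hyperbolic with unstable space $E^{cu}$. Its index is $(-1)^{u+1}$ if $G$ preserves the orientation of the bundle $E^{cu}$ over $\R^d$, and $(-1)^u$ otherwise. All indices being equal, $G$ has exactly one fixed point. Consequently $h$ maps ${\rm Per}(f)$ onto ${\rm Per}(A)$. Also, two lifts of periodic points with the same image under $H$ are fixed by a common $G$, so they coincide.

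Each periodic orbit contains a point $p$ with $J_n(f^{-n}p)\ge e^{cn}$ for all $n\ge0$: take the point where the partial sums of $\log J-c$ are largest. Since $J$ is the conorm of $Df|_{E^{cu}}$, such points have unstable manifolds of uniform size. Any two of them that are close enough are homoclinically related. So there are finitely many homoclinic classes. By Theorem \ref{thm:BGY} each is hyperbolic, hence a transitive locally maximal set. Their images under $h$ cover $\T^d$. One of them, say $\Omega$, has an image with interior, and $h(\Omega)=\T^d$ by transitivity of $A$.

Let $\tilde\Omega$ be the preimage of $\Omega$ in $\R^d$. The map $F\times F$ acts on the compact space
$$
Y=\{(x,y)\in\tilde\Omega\times\tilde\Omega:\ Hx=Hy\}/\Z^d,
$$
where $\Z^d$ acts diagonally. Given a fine periodic pseudo-orbit in $Y$, shadow each coordinate by a periodic orbit in $\Omega$. The two lifted orbits stay at bounded distance, so they coincide by the first paragraph. Thus the chain recurrent set of $Y$ lies in the diagonal. Every point of $Y$ therefore has its $\alpha$- and $\omega$-limit sets in the diagonal. As the diagonal is chain transitive, every point of $Y$ is chain recurrent, and $Y$ is the diagonal. So $h:\Omega\to\T^d$ is a homeomorphism. By invariance of domain $\Omega$ is open, and $\Omega=\T^d$.
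\end{proof}

Now $H$ is a homeomorphism and $f$ is proper. The unstable leaves $W^{cu}$ of the Anosov map $F$ are sent by $H$ to the cosets of $L^u$. By the closing lemma every invariant measure has center exponent $c$, so
\begin{equation}\label{eq:Jn}
J_n(x)=e^{cn+o(n)}\qquad\text{uniformly in }x .
\end{equation}
Thus $F^{-n}$ multiplies center lengths by $e^{-cn+o(n)}$, and strong unstable lengths by at most $\kappa^ne^{-cn+o(n)}$. In particular each center curve lies in a leaf of $W^{cu}$. We write $|I|$ for the length of an arc $I$.

\begin{lemma}\label{lem:hol}
Given $R,\e>0$, there is $C$ with the following property. If $I,I'$ are center arcs of length at most $R$, whose corresponding endpoints are joined by strong unstable arcs of length at most $R$, then $|I'|\le C|I|^{1-\e}$.
\end{lemma}

\begin{proof}
For large $m$, the arc $F^{-m}I'$ is so short that its length is at most twice the distance between its ends. Hence $|F^{-m}I'|\le2|F^{-m}I|+4R\kappa^me^{-cm+o(m)}$, which gives $|I'|\le e^{o(m)}(|I|+\kappa^m)$. For small $|I|$, choose $m$ with $\kappa^m$ comparable to $|I|$. For $|I|$ bounded below there is nothing to prove.
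\end{proof}

\begin{lemma}\label{lem:center}
There is an $A$-invariant splitting $L^u=\R\mathbf e\oplus V$ such that $A\mathbf e=\lambda\mathbf e$ with $|\lambda|=e^c$, and all eigenvalues on $V$ have larger modulus. The complete center curves are the preimages under $H$ of the lines parallel to $\mathbf e$. Along them, $H$ and $H^{-1}$ are uniformly locally $(1-\e)$-H\"older for every $\e\in(0,1)$.
\end{lemma}

\begin{proof}
Split $L^u=L\oplus V$, where $L$ corresponds to the eigenvalues of modulus at most $e^c$ and $V$ to the others. If $x,y$ lie on a center curve, then $|A^n(Hx-Hy)|\le e^{cn+o(n)}$ by \eqref{eq:Jn}, so $Hx-Hy\in L$. In particular $L\neq0$.

Suppose $\dim L\ge2$. Take a short center arc $\gamma$ and a small neighborhood $O$ of its midpoint in $W^{cu}$. For $x\in O$, let $\tau(x)$ be the arclength coordinate of the point where the strong unstable plaque of $x$ meets $\gamma$. Let $y$ and $y+v$ be the images of two distinct points of $\gamma$ near its midpoint. Let $w\in L$ be short and independent of $v$, and put $Q=y+[0,1]v+[0,1]w$. We can arrange that $H^{-1}Q\subset O$ and that, for some $t_1<t_2$, we have $\tau\circ H^{-1}<t_1$ on one side of $Q$ parallel to $w$, and $\tau\circ H^{-1}>t_2$ on the opposite side. For $t\in[t_1,t_2]$, the level set $\{\tau=t\}\cap H^{-1}Q$ then contains a continuum joining the two remaining sides. Its diameter is at least some $\delta_0>0$ independent of $t$.

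Cut $Q$ into at most $e^{2cn+o(n)}$ parallelograms whose images under $A^n$ have diameter below a small fixed constant. Call their preimages under $H$ cells. The images under $F^n$ of two points in a cell are joined by a center arc and a strong unstable arc, both of length at most $1$. Pulling back and applying Lemma \ref{lem:hol}, we find that $\tau$ oscillates by at most $e^{-cn+o(n)}$ on each cell.

If two points of a cell have the same value of $\tau$, then by properness their images under $F^n$ are at bounded distance in a strong unstable leaf. So a level set meets a cell in a set of diameter at most $\kappa^ne^{-cn+o(n)}$. Each level $t\in[t_1,t_2]$ therefore meets at least $\delta_0\kappa^{-n}e^{cn-o(n)}$ cells. Integrating over $t$ gives
$$
(t_2-t_1)\,\delta_0\,\kappa^{-n}e^{cn-o(n)}\le e^{2cn+o(n)}\,e^{-cn+o(n)},
$$
which fails for large $n$. Thus $L=\R\mathbf e$ for a unit eigenvector $\mathbf e$, with eigenvalue $\lambda$.

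The map $H$ sends a complete center curve into a line parallel to $\mathbf e$. It does so locally injectively, hence monotonically. By uniform continuity of $H^{\pm1}$, the images of unit center arcs have lengths bounded above and below. So the image is the whole line, and long arcs have length comparable to that of their images. Iterating a unit arc gives $|\lambda|=e^c$. Finally, by \eqref{eq:Jn}, an arc whose image has length comparable to $|\lambda|^{-n}$ has length $|\lambda|^{-n+o(n)}$. This is the H\"older property.
\end{proof}

An entropy argument now takes the place of the Livshits theorem. It is in the spirit of the invariance principle of \cite{TY}. For smooth maps, a related link between maximal entropy and joint integrability appears in \cite{Hu}.

\begin{proposition}\label{prop:int}
If $A$ is irreducible, then $f$ is $su$-integrable.
\end{proposition}

\begin{proof}
In a leaf of $W^{cu}$, a strong unstable leaf and a complete center curve meet exactly once. Indeed, backward iteration reduces both existence and uniqueness to local transversality. So for $y\in\R^d$ and $w\in V$, the set $H(W^u(H^{-1}y))$ meets the line $y+w+\R\mathbf e$ in one point
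$$
\Phi_w(y)=y+w+g(y,w)\mathbf e .
$$
We have $\Phi_{w+w'}=\Phi_w\Phi_{w'}$ and $A\Phi_w=\Phi_{Aw}A$, and $g$ is $\Z^d$-periodic in $y$. It is continuous for small $w$ by transversality, hence for all $w$. Thus $\Phi$ is a continuous action of $V$ on $\T^d$. Each $\Phi_w$ maps lines parallel to $\mathbf e$ increasingly onto such lines, and acts on $\R^d/\R\mathbf e$ as a translation. By properness and Lemmas \ref{lem:hol} and \ref{lem:center},
\begin{equation}\label{eq:Phi}
|\Phi_w(I)|\le C_\e|I|^{1-\e}
\end{equation}
for every $\e\in(0,1)$, all $w$ in the unit ball $B$ of $V$, and all segments $I$ parallel to $\mathbf e$ with $|I|\le1$.

\begin{claim}
Every $\Phi_w$ preserves Lebesgue measure.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\nu$ be the average of $(\Phi_w)_*\Leb$ over $w\in B$. Let $\mu$ be a limit point of $\mu_n=\frac1n\sum_{j<n}A^j_*\nu$. The measure $A^j_*\nu$ is the average of $(\Phi_{A^jw})_*\Leb$ over $w\in B$. Applying $\Phi_v$ to it replaces $B$ by $B+A^{-j}v$, which changes it by $o(1)$ in total variation as $j\to\infty$. So $\mu$ is invariant under $\Phi$, as well as under $A$.

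Let $\mathcal P$ be a finite partition of small diameter with $\mu$-null boundaries, and $\mathcal P^n=\bigvee_{j<n}A^{-j}\mathcal P$. Each atom of $\mathcal P^n$ lifts into a translate of
$$
B^s+A^{-n}B+[-|\lambda|^{-n},|\lambda|^{-n}]\,\mathbf e,
$$
where $B^s$ is the unit ball of $L^s$. By \eqref{eq:Phi} and Fubini's theorem, its $\nu$-measure is at most $C_\e|\det A|_V|^{-n}|\lambda|^{-(1-\e)n}$. Since $h_{\rm top}(A)=\log|\lambda|+\log|\det A|_V|$, the partition entropies satisfy
$$
\liminf_{n\to\infty}\tfrac1n{\rm H}_\nu(\mathcal P^n)\ge h_{\rm top}(A).
$$
Misiurewicz's inequality (see the proof of \cite[Theorem 8.6]{W}) reads
$$
\tfrac1q{\rm H}_{\mu_n}(\mathcal P^q)\ge\tfrac1n{\rm H}_\nu(\mathcal P^n)-\tfrac{2q}n\log\#\mathcal P .
$$
Letting $n$ and then $q$ tend to infinity, we get $h_\mu(A)\ge h_{\rm top}(A)$. Lebesgue measure is the only measure of maximal entropy of $A$, so $\mu=\Leb$.
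\end{proof}

Apply the claim to thin boxes around a segment parallel to $\mathbf e$. By Fubini's theorem and continuity, $\Phi_w$ preserves the length of the segment. Hence $g(y+t\mathbf e,w)=g(y,w)$ for all $t$. By irreducibility $\R\mathbf e$ is dense in $\T^d$, so $g(y,w)=g(w)$. The group law makes $g$ linear, and $g(Aw)=\lambda g(w)$. As $\lambda$ is not an eigenvalue on $V$, we conclude that $g=0$.

Let $\ell$ be a functional with kernel $L^s\oplus V$. Then $\ell\circ H$ is constant on all strong leaves. It is nowhere locally constant, since $H$ is a homeomorphism. By Remark \ref{rk:open}, $\Gamma=\T^d$.
\end{proof}

\section{Rigidity of the center exponent}\label{sec:rig}

In this section $f$ is proper and non-accessible, and satisfies \eqref{eq:dim}. We take $\ell,\lambda,\varphi,V$ from Proposition \ref{prop:linear}. Note that $\varphi\circ F=\lambda\varphi$ and that $\varphi-\ell$ is periodic.

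\begin{proposition}\label{prop:rig}
If $|\lambda|$ is not a Pisot number, then $f$ is $su$-integrable and every invariant measure has center exponent $\log|\lambda|=\log\lambda_c(A)$. Hence $f$ is Anosov.
\end{proposition}

The underlying idea is due to Gogolev \cite{G} and Gan--Shi \cite{GaS}. One compares two orbits on a strong unstable leaf, one of which spends a definite fraction of its time at a chosen place. We carry this out without periodic points and without a conjugacy.

Let $X\subset\R^d$ be the set where $\varphi$ is not locally constant. It is nonempty, closed, invariant under $F$ and $\Z^d$, and saturated by strong leaves. By Remark \ref{rk:open}, $X\subset\tilde\Gamma$. The limits
$$
\chi_-=\lim_{n\to\infty}\frac1n\min_X\log J_n,\qquad\chi_+=\lim_{n\to\infty}\frac1n\max_X\log J_n
$$
are the extreme center exponents of ergodic measures on $X/\Z^d$. For $r\ne0$ put
$$
\rho(x,r)=\dist\big(x,\varphi^{-1}(\varphi(x)+r)\big).
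$$
The following facts are immediate.
\begin{itemize}
\item The function $\rho$ is periodic in $x$, and nondecreasing in $|r|$ for each sign of $r$.
\item It is bounded when $|r|$ is bounded, and bounded away from $0$ when $|r|$ is.
\item The ratio $\rho(Fx,\lambda r)/\rho(x,r)$ is bounded away from $0$ and $\infty$.
\item If $\varphi(x)=\varphi(y)$, then $|\rho(x,r)-\rho(y,r)|\le\dist(x,y)$.
\item A point $x$ lies in $X$ exactly when $\inf_r\rho(x,r)=0$.
\end{itemize}
The second part of the next lemma adapts the usual H\"older estimate for holonomies \cite{PSW}.

\begin{lemma}\label{lem:rho}
Let $\e\in(0,1)$ and $R>0$.
\begin{enumerate}
\item There is $\delta>0$ such that if $\rho(x,r)\le\delta$ or $\rho(Fx,\lambda r)\le\delta$, then
\begin{equation}\label{eq:step}
e^{-\e}J(x)\le\frac{\rho(Fx,\lambda r)}{\rho(x,r)}\le e^{\e}J(x).
\end{equation}
\item There is $C$ such that if $x,y$ lie on one $su$-leaf, $|x-y|\le R$ and $0<|r|\le1$, then
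\begin{equation}\label{eq:hol}
\rho(y,r)\le C\rho(x,r)^{1-\e}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\rho(x,r)$ is small. By Lemma \ref{lem:local}, the level $\varphi(x)+r$ is reached from $x$ along a center arc of length $(1+o(1))\rho(x,r)$. The image of this arc gives the upper bound in \eqref{eq:step}. The same argument for $F^{-1}$ gives the lower bound.

For Item 2, Proposition \ref{prop:linear} reduces us to two points at bounded distance in one strong leaf. We treat an unstable leaf; for a stable leaf, iterate forward instead. Take a small $\eta>0$ with $\kappa e^{2\eta}\le\sqrt\kappa$. Choose $\delta$ so that \eqref{eq:step} holds with error $\eta$ at threshold $2\delta$, and $\log J$ oscillates by at most $\eta$ on $\delta$-balls. A bounded number of iterates changes $\rho$ by a bounded factor, so we may assume $d_u(x,y)\le\delta$. Put
$$
d_j=d_u(F^{-j}x,F^{-j}y),\qquad\rho_j=\rho(F^{-j}x,\lambda^{-j}r),\qquad\rho_j'=\rho(F^{-j}y,\lambda^{-j}r).
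$$
As long as $\rho_j<d_j$, both $\rho_j$ and $\rho_j'$ are at most $2\delta$. Then \eqref{eq:ph} and \eqref{eq:step} give
$$
\frac{d_{j+1}}{\rho_{j+1}}\le\sqrt\kappa\,\frac{d_j}{\rho_j},\qquad
\frac{\rho_j'}{\rho_j}\le e^{3\eta}\,\frac{\rho_{j+1}'}{\rho_{j+1}} .
$$
So there is a first $n$ with $d_n\le\rho_n$, and $n\le1+2\log^+(\delta/\rho_0)/|\log\kappa|$. At this time $\rho_n'\le2\rho_n$. Hence $\rho_0'\le2e^{3\eta n}\rho_0\le C\rho_0^{1-6\eta/|\log\kappa|}$, and $\eta$ is arbitrarily small.
\end{proof}

\begin{lemma}\label{lem:nonneg}
We have $\chi_-\ge0$. For each $\e>0$ there is $C$ such that, for all $x\in X$, all $n\geq0$ and either sign,
\begin{equation}\label{eq:lower}
J_n(x)\,\rho(x,\pm|\lambda|^{-n})\ge C^{-1}e^{-\e n}.
\end{equation}
\end{lemma}

\begin{proof}
If $\chi_-<0$, there are $x\in X$ and $\e>0$ with $e^{\e n}J_n(x)\to0$. Choose $r\neq0$ with $\rho(x,r)$ small enough. Induction using \eqref{eq:step} gives $\rho(F^nx,\lambda^nr)\le e^{\e n}J_n(x)\rho(x,r)\to0$. This is impossible, as $|\lambda^nr|\to\infty$.

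Now let $r=\pm|\lambda|^{-n}$, and take $\delta<\inf\rho(\cdot,\pm1)$ as in Lemma \ref{lem:rho}. Let $j\le n$ be the first time at which $\rho(F^jx,\lambda^jr)>\delta$. Then $\delta<e^{\e j}J_j(x)\rho(x,r)$. Since $\chi_-\ge0$, we also have $J_{n-j}(F^jx)\ge C^{-1}e^{-\e(n-j)}$. Multiplying gives \eqref{eq:lower}.
\end{proof}

By Lemma \ref{lem:local}, there is a compact center arc $\gamma_0$ on which $\varphi$ is not constant. Fix a nondegenerate compact interval $I_0$ in the interior of $\varphi(\gamma_0)$. Let $\len(t,b)$ be the length of the arc $\gamma_0\cap\varphi^{-1}[t-b,t+b]$. By the pigeonhole principle, for every small $b>0$ there are $t,t'\in I_0$ with
\begin{equation}\label{eq:pigeon}
\len(t,b)\le Cb,\qquad\len(t',b)\ge C^{-1}b .
\end{equation}

\begin{lemma}\label{lem:dom}
Every eigenvalue $\mu$ of $A|_V$ satisfies $|\mu|>|\lambda|$. So $\lambda$ is simple and $|\lambda|=\lambda_c(A)$.
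\end{lemma}

\begin{proof}
Let $b=|\lambda|^{-n}$, take $t$ as in \eqref{eq:pigeon}, and let $q$ be an endpoint of the possibly degenerate arc $\gamma_0\cap\varphi^{-1}(t)$. Then $q\in X$ and $\rho(q,b)\le Cb$. By \eqref{eq:hol} and \eqref{eq:lower}, on a ball of any fixed radius about $q$ in $W^u(q)$ we have $J_n\ge C^{-1}e^{-\e n}|\lambda|^{(1-\e)n}$.

Fix a unit vector $v\in V$ with $|A^nv|\le C|\mu|^n$ for all $n\ge0$. Consider the path in $W^u(q)$ that $H$ sends to $H(q)+[0,1]v$, and let $q'$ be its endpoint. Cut it into at most $C|\mu|^n$ pieces whose images under $H\circ F^n$ have length at most $1$. By properness, the images under $F^n$ of consecutive cut points are joined by unstable arcs of bounded length. Pulling these arcs back and using \eqref{eq:ph}, we get
$$
d_u(q,q')\le C|\mu|^n\kappa^ne^{\e n}|\lambda|^{-(1-\e)n}.
$$
The left side is bounded away from $0$ because $|Hq-Hq'|=1$. Hence $|\mu|\ge|\lambda|/\kappa$.
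\end{proof}

Let $p$ be the minimal polynomial of $\lambda$. As $\lambda$ is simple, we have a rational invariant splitting
\begin{equation}\label{eq:U}
\R^d=U_1\oplus U_2,\qquad U_1=\ker p(A),\qquad U_2={\rm Im}\,p(A)\subset\ker\ell .
\end{equation}
The arithmetic hypothesis enters only through the next lemma.

\begin{lemma}\label{lem:arith}
Suppose $|\lambda|$ is not a Pisot number, and let $T>0$. There are $C,D>0$ such that for all $|t|\le T$ and $0<b<1$, one can find $k\in\Z^d$ and $v\in V$ with
$$
|\ell(k)-t|\le b,\qquad|k-v|\le C,\qquad|v|\le Cb^{-D}.
$$
\end{lemma}

\begin{proof}
Since $A$ is hyperbolic, $p$ has a root $\mu_0\neq\lambda$ with $|\mu_0|>1$. The ring $\Z[\lambda]$ is a lattice in the product of the archimedean completions of $\mathbb Q(\lambda)$. By Minkowski's convex body theorem, there is $P\in\Z[x]$ with $P(\lambda)\ne0$ and $|P(\mu)|<1$ for all roots $\mu\ne\mu_0,\bar\mu_0$ of $p$.

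Choose $k_0\in\Z^d\cap U_1$ with $\ell(k_0)\ne0$, and put $k_j=P(A)^jk_0$. Then $\ell(k_j)=P(\lambda)^j\ell(k_0)$ with $0<|P(\lambda)|<1$. The $L^s$-components of the $k_j$ decay exponentially, and $|k_j|$ grows at most exponentially. Choose integers $n_0,n_1,\dots$ successively so that
$$
\Big|t-\sum_{i\le j}n_i\ell(k_i)\Big|\le|\ell(k_j)|\qquad\text{for all }j .
$$
They are bounded independently of $t$. Stop at the first $j$ with $|\ell(k_j)|\le b$, and set $k=\sum_{i\le j}n_ik_i$. Then $|k|\le Cb^{-D}$ for a suitable $D$. Both $\ell(k)$ and the $L^s$-component of $k$ are bounded, so $k$ is at bounded distance from $V$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rig}]
Take $T$ with $I_0-\ell([0,1]^d)\subset[-T,T]$, and $D$ from Lemma \ref{lem:arith}. Fix $\beta\in(0,1)$ with $|\lambda|^{D\beta}<a^{1-\beta}$. For a large integer $N$, write
$$
n=\lfloor\beta N\rfloor,\qquad m=N-n,\qquad b=|\lambda|^{-n}.
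$$

\begin{claim}\label{clm:move}
There is $R$, independent of $N$, with the following property. For all $z\in X$ and $t\in I_0$, there are $z'\in W^u(z)$, an integer translate $x$ of $F^mz'$, and a point $q\in\gamma_0$ on the $su$-leaf of $x$, such that
$$
|z-z'|\le R,\qquad|x-q|\le R,\qquad|\varphi(q)-t|\le b .
$$
\end{claim}

\begin{proof}[Proof of the claim]
Choose $k'\in\Z^d$ with $y=H(F^mz)+k'\in[0,1]^d$. Apply Lemma \ref{lem:arith} to $t-\ell(y)$, obtaining $k$ and $v$. For large $N$ we have $|A^{-m}v|\le Ca^{-m}|\lambda|^{Dn}\le1$. Proposition \ref{prop:linear} gives $z'\in W^u(z)$ with $Hz'=Hz-A^{-m}v$. Put $x=F^mz'+k'+k$. Then $Hx=y+k-v$ is bounded, and $|\varphi(x)-t|\le b$. The $su$-leaf of $x$ separates the ends of $\gamma_0$, so it meets $\gamma_0$ at some $q$.
\end{proof}

\noindent{\bf Step 1: $\rho$ decays exponentially on $X$.} Choose $t\in I_0$ with $\len(t,2b)\le Cb$, and apply the claim to any $z\in X$. For both signs $\rho(q,\pm b)\le Cb$, so $\rho(F^mz',\pm b)\le Cb^{1-\e}$ by \eqref{eq:hol}. We iterate backward, using \eqref{eq:step} and the bound $J_j\ge C^{-1}e^{(\chi_--\e)j}$ on $X$. This gives
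$$
\rho(F^{m-j}z',\pm|\lambda|^{-j}b)\le Cb^{1-\e}e^{-(\chi_--2\e)j},\qquad0\le j\le m .
$$
The induction is legitimate when $2\e<\beta(1-\e)\log|\lambda|$ and $N$ is large. Indeed, as $\chi_-\ge0$, the right side is at most $Cb^{1-\e}e^{2\e N}$, which is below the threshold $\delta$. Now take $j=m$, pass from $z'$ to $z$ by \eqref{eq:hol}, and let $N\to\infty$ and then $\e\to0$. For both signs we obtain
\begin{equation}\label{eq:decay}
\limsup_{N\to\infty}\frac1N\log\sup_{z\in X}\rho(z,\pm|\lambda|^{-N})\le-\beta\log|\lambda|-(1-\beta)\chi_-<0 .
\end{equation}

\noindent{\bf Step 2: $X=\R^d$.} Otherwise, apply Lemma \ref{lem:local} to a point of $\partial X$ and a nearby point outside $X$. Since $X$ is saturated, some complete center curve $\gamma$ meets both $X$ and its complement. Let $z\in X$ be an endpoint of a component of $\gamma\setminus X$. Along $\gamma$, the monotone function $\varphi$ is constant on one side of $z$. So $\varphi-\varphi(z)$ omits one sign near $z$ in $\gamma$. By Lemma \ref{lem:local}, it omits this sign near $z$ in $\R^d$. For $r$ of that sign, $\rho(z,r)$ is bounded away from $0$, contradicting \eqref{eq:decay}. Thus $X=\tilde\Gamma=\R^d$, and $f$ is $su$-integrable.

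\medskip
\noindent{\bf Step 3: the exponents.} We now know that $\rho(\cdot,r)\to0$ uniformly as $r\to0$. So for $1\le|\theta|\le3$ and any $\e$, estimate \eqref{eq:step} applies to $(F^jz,\lambda^j\theta|\lambda|^{-N})$ for all but a bounded number of $j\in[0,N]$. At $j=N$, the value of $\rho$ is bounded away from $0$ and $\infty$. Hence, uniformly in $z$,
\begin{equation}\label{eq:dict}
\log\rho(z,\theta|\lambda|^{-N})=-\log J_N(z)+o(N).
\end{equation}
With \eqref{eq:decay} this gives $\chi_-\ge\beta\log|\lambda|+(1-\beta)\chi_-$, that is, $\chi_-\ge\log|\lambda|$.

For the opposite bound, apply Claim \ref{clm:move} to any $z$ and to the point $t'$ of \eqref{eq:pigeon}. On one side of $q$, the arc $\gamma_0$ stays in $\varphi^{-1}[t'-b,t'+b]$ for length at least $C^{-1}b$. By monotonicity and Lemma \ref{lem:local}, $\rho(q,\pm3b)\ge C^{-1}b$ for one of the signs. Then \eqref{eq:hol} and \eqref{eq:dict} give $\log J_n(F^mz')\le n\log|\lambda|+o(N)$. They also give $\log J_N(z)=\log J_N(z')+o(N)$. Therefore
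$$
\log J_N(z)\le m\chi_++n\log|\lambda|+o(N)
$$
uniformly in $z$. So $\chi_+\le(1-\beta)\chi_++\beta\log|\lambda|$, that is, $\chi_+\le\log|\lambda|$.

Thus $\chi_-=\chi_+=\log|\lambda|>0$, and $E^c$ is uniformly expanded. Lemma \ref{lem:dom} identifies $|\lambda|$ with $\lambda_c(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:classes}]
Item 1 implies Item 2 because $A$ is hyperbolic. Item 2 implies Item 3 by Lemma \ref{lem:Anosov} and Proposition \ref{prop:int}. Item 3 implies Item 4 by Lemma \ref{lem:proper}. Assume Item 4 and \eqref{eq:dim}. Since $A$ is irreducible and $\dim L^u\ge2$, the number $\lambda$ has another conjugate outside the unit circle. Proposition \ref{prop:rig} then gives Item 1. The corollary follows from Lemma \ref{lem:proper}.
\end{proof}

\section{Ergodicity and reducible automorphisms}\label{sec:erg}

Item 1 of Theorem \ref{thm:reducible} follows from Lemma \ref{lem:dom} and Proposition \ref{prop:rig}. In the Pisot case, we use the invariant volume in place of Lemma \ref{lem:arith}.

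\begin{proof}[Proof of Theorem \ref{thm:reducible}, Item 2]
We keep the notation of Section \ref{sec:rig}, and may assume that $|\lambda|$ is a Pisot number. Then $U_1=\R\mathbf e\oplus(U_1\cap L^s)$, where $A\mathbf e=\lambda\mathbf e$. Let $\xi$ be the projection onto $U_1\cap L^s$ along $\R\mathbf e\oplus U_2$. As $\lambda$ is an algebraic unit, $p$ has a root $\mu$ with $|\mu|<1$. Let $\zeta:\R^d\to\mathbb C$ be a nonzero linear map with $\zeta\circ A=\mu\zeta$. It factors through $\xi$.

\begin{claim}\label{clm:vol}
There is $c>0$ such that, for every $R$, the set $Z_j=\{|\zeta\circ H-\omega|\le|\mu|^j\}$ meets each ball of radius $R$ in volume at most $C_Re^{-cj}$, uniformly in $\omega\in\mathbb C$.
\end{claim}

\begin{proof}[Proof of the claim]
Since $f$ is $C^{1+\alpha}$, the foliation $W^s$ is absolutely continuous with bounded densities. So it suffices to bound the leaf volume of $Z_j$ in unit balls of stable leaves. Fix $j_0$ with $|\mu|^{j_0}\le\frac14$ and $\kappa^{j_0}\le\frac12$. Note that $F^{-j}Z_j=\{|\zeta\circ H-\mu^{-j}\omega|\le1\}$.

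Recall that $H$ maps stable leaves onto cosets of $L^s$, uniformly properly. So at bounded stable distance from any $y\in F^{-j}Z_{j+j_0}$ there is a point where $|\zeta\circ H-\mu^{-j}\omega|=\frac12$. Hence there are constants $r_0,R_0$ such that the stable $R_0$-ball about $y$ contains a stable $r_0$-ball lying in $F^{-j}(Z_j\setminus Z_{j+j_0})$.

Let $D_j$ be the stable ball of radius $1+2R_0\kappa^j$ about a given point, and let $v_j$ be the leaf volume of $Z_j\cap D_j$. Take a maximal $2R_0$-separated subset of $F^{-j}(Z_{j+j_0}\cap D_{j+j_0})$. The $2R_0$-balls about its points cover that set. The associated $r_0$-balls are disjoint, and $F^j$ maps them into $D_j\cap(Z_j\setminus Z_{j+j_0})$. The stable Jacobian of $F^j$ has bounded distortion on stable $2R_0$-balls. Therefore $v_{j+j_0}\le K(v_j-v_{j+j_0})$ for a uniform constant $K$, and $v_j$ decays exponentially.
\end{proof}

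Fix a small $\delta>0$. Given $x\in\R^d$ and $n$, let $B$ be the ball about $x$ of radius
$$
\rho_*=\min\{\rho(x,|\lambda|^{-n}),\ \rho(x,-|\lambda|^{-n}),\ \delta\}.
$$
It embeds in $\T^d$, and so does $F^nB$. On $F^nB$, the functions $\varphi$ and $\xi\circ H$ have bounded oscillation, and $\zeta\circ H$ oscillates by at most $C|\mu|^n$. In particular $F^nB$ lies at bounded distance from a coset of $U_2$.

The lattice $\Z^d\cap U_2$ is cocompact in $U_2$ and leaves $\zeta\circ H$ invariant. Cutting $F^nB$ into pieces and translating them by this lattice, we move it injectively into a ball of fixed radius. Claim \ref{clm:vol} and invariance of volume give $\rho_*^d\le Ce^{-cn}$.

So for all large $n$ and all $x$, one of the numbers $\rho(x,\pm|\lambda|^{-n})$ is at most $Ce^{-cn/d}$. Hence $X=\R^d$, and $f$ is $su$-integrable. By \eqref{eq:lower} with $\e<c/d$, the center is uniformly expanded.
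\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ergodic}]
If $f$ is accessible, it is ergodic by \cite{BW}. If not, it is a conservative $C^{1+\alpha}$ Anosov diffeomorphism by Theorem \ref{thm:reducible}, and so again ergodic. The last assertion follows from Lemma \ref{lem:proper}.
\end{proof}

Finally, we show that the two algebraic hypotheses cannot be relaxed for any partially hyperbolic $A$.

\begin{proposition}\label{prop:examples}
Let $A$ be an Anosov automorphism with a partially hyperbolic splitting $L^s\oplus\R\mathbf e\oplus V$, where $A\mathbf e=\lambda\mathbf e$ and $|\lambda|>1$.
\begin{enumerate}
\item If $|\lambda|$ is a Pisot number, then $A$ is a $C^\infty$ limit of $su$-integrable Anosov diffeomorphisms having a fixed point with center exponent different from $\log|\lambda|$.
\item If $A$ is reducible, then $A$ is a $C^\infty$ limit of accessible conservative Anosov diffeomorphisms all of whose center exponents equal $\log|\lambda|$.
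\end{enumerate}
\end{proposition}

\begin{proof}
Define $U_1,U_2$ by \eqref{eq:U}, and let $\ell$ vanish on $L^s\oplus V$ with $\ell(\mathbf e)=1$. For a nonzero integer functional $k$ and small $\e>0$, put
$$
\psi(x)=\e\sin2\pi k(x),\qquad F(x)=Ax+\psi(x)\mathbf e .
$$
Then $f$ is Anosov, $E^c=\R\mathbf e$, and $H(x)=x+\Psi(x)\mathbf e$ with $\Psi=\sum_{n\ge0}\lambda^{-n-1}\psi\circ F^n$.

For Item 1, take $k$ vanishing on $U_2$. Then $k(\mathbf e)\ne0$, because $A|_{U_1}$ is irreducible. The Pisot condition gives $V\subset U_2$, so $F(x+v)=F(x)+Av$ for $v\in V$. Thus $E^u=V$, and $\ell\circ H=\ell+\Psi$ is constant on all strong leaves. It is nowhere locally constant, so $f$ is $su$-integrable by Remark \ref{rk:open}. The center multiplier at $0$ is $\lambda+2\pi\e k(\mathbf e)$.

For Item 2, we have $U_1\ne\R^d$, and we take $k$ vanishing on $U_1$. Then $Df(\mathbf e)=\lambda\mathbf e$, the map $f$ preserves Lebesgue measure, and $\psi\circ F^n=\psi\circ A^n$. Suppose $f$ is not accessible. Proposition \ref{prop:linear} and Lemma \ref{lem:dom} give
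$$
W^u(x)=\{x+v+(\Psi(x)-\Psi(x+v))\mathbf e:\ v\in V\}
$$
for $x\in\tilde\Gamma$, and $\tilde\Gamma=\R^d$ by Remark \ref{rk:open}. Since $E^u$ is uniformly transverse to $\mathbf e$, the function $\Psi$ is Lipschitz along $V$. Its Fourier coefficient at the frequency $k\circ A^n$ has modulus $\e|\lambda|^{-n-1}/2$. Hence $\|k\circ A^n|_V\|\le C|\lambda|^n$, which forces $k|_V=0$. So $k$ vanishes on $L^u$, contradicting the density of $\Z^d+L^u$.
\end{proof}

\end{document}
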